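\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\IKM}{\mathbf{IKM}}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Linear independence of Bessel moments]{Linear independence of Bessel moments\\ at almost every loop order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J72, 33C10 (Primary); 12H05, 81T18 (Secondary)}

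\begin{abstract}
For fixed $a$ and $n>2a$, the Bessel moments $\int_0^\infty I_0(t)^aK_0(t)^{n-a}t^{2j+1}\D t$, $j\geq0$, span a $\Q$-vector space of dimension at most $\lceil n/2\rceil$. We prove that, for each $a$, this dimension is at least $n^{1/3}/\log^2n$ for almost all $n$, and that it exceeds any given constant for all but $O(\log^5x)$ integers $n\leq x$. This applies to vacuum diagrams, to on-shell sunrise diagrams, and to every fixed row of the Broadhurst--Mellit matrices. The proof estimates a single determinant built from many loop orders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equal-mass vacuum and sunrise diagrams in two-dimensional quantum field theory are the cases $a=0$ and $a=1$ of the Bessel moments \cite{BBBG,Broadhurst}
\begin{equation}
\IKM(a,b;c):=\int_0^\infty[I_0(t)]^a[K_0(t)]^bt^c\D t,\qquad b>a\geq0,\quad c\geq0.
\end{equation}
The number $n=a+b$ of Bessel factors determines the loop order, and the odd powers of $t$ account for repeated propagators. The numbers that occur at one loop order span the space
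\begin{equation}\label{eq:B}
\B_{a,n}:=\operatorname{span}_\Q\{\IKM(a,n-a;2j+1)\mid j\in\Z_{\geq0}\},\qquad n>2a.
\end{equation}
For $n=2k+1$ and $n=2k+2$, the moments with $1\leq a\leq k$ and $0\leq j<k$ fill the $k\times k$ Broadhurst--Mellit matrices $\mathbf M_k$ and $\mathbf N_k$, whose rows are indexed by $a$.

Much is known about relations among these numbers. The Borwein--Salvy recursion \cite{BS} gives $\dim\B_{a,n}\leq\lceil n/2\rceil$, and Zhou \cite{ZhouDep} lowered this bound by one for $a\geq1$. Zhou also evaluated $\det\mathbf M_k$ and $\det\mathbf N_k$ \cite{ZhouDet}. Fres\'an--Sabbah--Yu \cite{FSY} proved quadratic relations that conjecturally account for all algebraic relations among the matrix entries. The upper bounds are therefore expected to be close to the truth.

Lower bounds are another matter. Desbois and Ouvry \cite[\S2.4]{DO} asked whether the irrationality of the vacuum moments can be established at a given loop order. The spaces $\B_{0,3}=\Q+\Q L(2,\chi_{-3})$ and $\B_{0,4}=\Q+\Q\zeta(3)$ have dimension $2$, by theorems of Calegari--Dimitrov--Tang \cite{CDT} and Ap\'ery \cite{Apery}. Outside a few small values of $n$ where closed forms are available, we know of no published proof that any $\B_{a,n}$ has dimension greater than $1$. In this work we show that the dimension is at least a power of $n$ at almost every loop order.

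\begin{theorem}[Loop orders of small dimension are rare]\label{thm:main}
There is an absolute constant $C$ such that, for all integers $a\geq0$, $\delta\geq1$ and all real $x\geq2$,
\begin{equation}
\#\{n\in\Z\cap(x,2x]\mid n>2a,\ \dim_\Q\B_{a,n}\leq\delta\}\leq C(a+1)^2\delta^3\log^4x.
\end{equation}
The same holds for the even moments, that is, with $2j+1$ replaced by $2j$ in \eqref{eq:B}.
\end{theorem}

\begin{corollary}[Linear independence at a single loop order]\label{cor:main}
Fix $a\geq0$.
\begin{enumerate}
\item[(a)] For all $n$ outside a set of density zero,
\begin{equation}
\frac{n^{1/3}}{\log^2n}\leq\dim_\Q\B_{a,n}\leq\Big\lceil\frac n2\Big\rceil .
\end{equation}
For these $n$, any $\lceil n/2\rceil$ of the moments in \eqref{eq:B} include at least $n^{1/3}/\log^2n$ that are linearly independent over $\Q$.
\item[(b)] If $a\geq1$, then for all $k$ outside a set of density zero, the $a$-th row of $\mathbf M_k$ contains at least $k^{1/3}/\log^2k$ entries that are linearly independent over $\Q$. The same is true of $\mathbf N_k$.
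\item[(c)] For all but $O(\log^5x)$ integers $n\leq x$, fewer than $\lceil n/2\rceil$ terms of the infinite sequence $\IKM(a,n-a;2j+1)$, $j\geq0$, are rational.
\end{enumerate}
\end{corollary}

These results fall short of the expected linear growth, and they do not settle any prescribed value of $n$. On the other hand, they concern one loop order at a time, whereas the theorems of Ball--Rivoal \cite{BR} and Fischler \cite{Fischler} on odd zeta values bound the span of many weights taken together.

The proof compares upper and lower bounds for a determinant. This strategy goes back to Laurent's interpolation determinants \cite{Laurent}; for determinants of moments, see Zudilin \cite{Zudilin}, Brown \cite{Brown} and Fischler--Lai--Sprang--Zudilin \cite{FLSZ}. The difficulty specific to Bessel moments is that each step of their recursion divides by the ``frequencies'' $n,n-2,\dots$, and the least common multiple of these is exponential in $n$. We get around it with an unbalanced matrix. Its columns are indexed by forms of one large degree $m$ in $K_0,K_1$, and its rows by forms of many much smaller degrees $\beta$. This has two effects. The matrix splits into pieces of small rank, each of which involves few frequencies. Also, each row involves only one space $\B_{a,m+\beta}$, so relations between different loop orders never enter.

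In \S\ref{sec:red} we construct the matrix and bound the denominators of its minors. In \S\ref{sec:W} a Wro\'nskian argument shows that its rows are independent. In \S\ref{sec:rank} we show that the Bessel integrals themselves form a matrix of small approximate rank. The three estimates are combined in \S\ref{sec:proof}.

\section{Reduction of Bessel moments}\label{sec:red}

To treat both parities at once, we fix $\sigma\in\{1,2\}$ and from now on let $\B_{a,n}$ be the span of the numbers $\IKM(a,n-a;2j+\sigma-1)$, $j\geq0$.

\subsection{Closed functionals}

We begin with an algebraic form of integration by parts (cf.\ \cite{BS,FSY}).

\begin{definition}
Let $\theta$ be the derivation of $\Q[z,X,Y]$ given by
\begin{equation}
\theta z=2z,\qquad\theta X=-Y,\qquad\theta Y=-zX.
\end{equation}
Let $A_n$ be the subspace of forms of degree $n$ in $X,Y$. The \emph{weight} of the monomial $z^\ell X^{n-j}Y^j$ is $2\ell+j$. A $\Q$-linear map $\gamma\colon A_n\to\mathbb R$ is \emph{closed} if it vanishes on $(\theta+\sigma)A_n$, and \emph{rational} if its values lie in $\Q$.
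\end{definition}

For $h\in A_n$, define functions $h^{[i]}(t)$ by
\begin{equation}
h\big(t^2,\ K_0(t)+\lambda I_0(t),\ tK_1(t)-\lambda tI_1(t)\big)=\sum_ih^{[i]}(t)\lambda^i.
\end{equation}
The Bessel equation says that $(\theta h)^{[i]}=t\frac{\mathrm d}{\mathrm dt}h^{[i]}$. When $n>2a$, the function $h^{[a]}$ decays exponentially at infinity and grows at most like a power of $\log t$ at $0$. Hence
\begin{equation}
\mathcal I_a(h):=\int_0^\infty h^{[a]}(t)\,t^{\sigma-1}\D t
\end{equation}
is a closed functional on $A_n$, and
\begin{equation}\label{eq:IaX}
\mathcal I_a(z^jX^n)=\binom na\IKM(a,n-a;2j+\sigma-1)>0.
\end{equation}

\begin{lemma}[Behavior at the origin]\label{lm:origin}
The operator $\theta+\sigma$ is injective on $A_n$. A closed functional that vanishes on $z^kA_n$ for some $k$ is zero.
\end{lemma}

\begin{proof}
On each quotient $z^iA_n/z^{i+1}A_n$, the operator acts as $2i+\sigma-Y\partial_X$, which is invertible. Both claims follow, the second by descending induction on $k$.
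\end{proof}

\subsection{Reduction at infinity}

Put $z=t^2$ and $Y=tZ$. This embeds $A_n$ in the space $\widehat A_n$ of forms of degree $n$ in $X,Z$ over $\Q((1/t))$, and the weight becomes the exponent of $t$. We have $\theta t=t$, $\theta X=-tZ$ and $\theta Z=-tX-Z$.

The asymptotic series of $K_\nu(t)$ is $\sqrt{\pi/(2t)}\,e^{-t}\omega_\nu(t)$ \cite[\S7.23]{Watson}, where $\omega_\nu(t)=\sum_{k\geq0}\omega_{\nu,k}t^{-k}$ and
\[
\omega_{0,k}=\frac{(-1)^kk!}{32^k}\binom{2k}k^2,\qquad\omega_{1,k}=\frac{1+2k}{1-2k}\,\omega_{0,k}.
\]
Since $2k-1$ divides $\binom{2k}k$, we have
\begin{equation}\label{eq:omega}
\omega_{\nu,k}\in k!\,32^{-k}\Z,\qquad|\omega_{\nu,k}|\leq k!\qquad(\nu=0,1).
\end{equation}
The pairs $t^{-1/2}e^{\mp t}(\omega_0(\pm t),\pm\omega_1(\pm t))$ are formal solutions of the system for $(X,Z)$. Their Wro\'nskian gives $\omega_0(t)\omega_1(-t)+\omega_0(-t)\omega_1(t)=2$. Thus the substitutions
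\begin{equation}\label{eq:UV}
\begin{aligned}
X&=\omega_0(t)U+\omega_0(-t)V,&\qquad 2U&=\omega_1(-t)X+\omega_0(-t)Z,\\
Z&=\omega_1(t)U-\omega_1(-t)V,&2V&=\omega_1(t)X-\omega_0(t)Z
\end{aligned}
\end{equation}
are inverse to each other, and $\theta U=-(t+\frac12)U$, $\theta V=(t-\frac12)V$. The largest exponent of $t$ in an element of $\widehat A_n$ is the same in both coordinate systems.

We call $\epsilon=n-2i$ the \emph{frequency} of $U^{n-i}V^i$. Then
\begin{equation}\label{eq:diag}
(\theta+\sigma)(t^rU^{n-i}V^i)=\big(r+\sigma-\tfrac n2-\epsilon t\big)\,t^rU^{n-i}V^i.
\end{equation}
For $r\geq n$, set
\begin{equation}\label{eq:psi}
\psi_{r,\epsilon}:=-\sum_{k\geq0}k!\binom{r+\sigma-1-n/2}k\frac{t^{r-1-k}}{\epsilon^{k+1}}\quad(\epsilon\neq0),\qquad
\psi_{r,0}:=\frac{t^r}{r+\sigma-n/2}.
\end{equation}
By \eqref{eq:diag}, the operator $\theta+\sigma$ sends $\psi_{r,\epsilon}U^{n-i}V^i$ to $t^rU^{n-i}V^i$.

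\begin{definition}\label{def:red}
For $h=\sum_{i,r}h_{i,r}t^rU^{n-i}V^i\in\widehat A_n$, put
\[
\mathcal Rh:=\sum_{i}\sum_{r\geq n}h_{i,r}\,\psi_{r,n-2i}\,U^{n-i}V^i .
\]
Let $c_j(h)$ be the coefficient of $t^nX^{n-j}Z^j$ in $\mathcal Rh$, and set
\[
\red(h):=-\sum_{j\equiv n\ (\mathrm{mod}\ 2)}(n+\sigma-j)\,c_j(h)\,t^nX^{n-j}Z^j\in A_n.
\]
Finally, put $\gamma^\infty(h):=h_{n/2,\,n/2-\sigma}$ if $n$ is even, and $\gamma^\infty(h):=0$ if $n$ is odd.
\end{definition}

By \eqref{eq:diag}, $\gamma^\infty$ is a rational closed functional on $A_n$. Note that $\gamma^\infty(X^n)=0$ for $n>4$.

\begin{lemma}[Reduction to weight $n$]\label{lm:red}
If every monomial of $h\in A_n$ has weight greater than $n$, then $h-\red(h)\in(\theta+\sigma)A_n$.
\end{lemma}

\begin{proof}
We have $(\theta+\sigma)\mathcal Rh=h+O(t^{n-1})$. Expand $\mathcal Rh$ in the monomials $t^rX^{n-j}Z^j$, and let $F$ be the part with $r\geq n$. The derivation $\theta$ raises $r$ by $0$ or $1$. So $(\theta+\sigma)F-h$ is $O(t^n)$ and contains no exponent below $n$. Therefore
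\[
(\theta+\sigma)F-h=\sum_j(n+\sigma-j)\,c_j(h)\,t^nX^{n-j}Z^j.
\]
Since $\theta$ preserves the parity of $r+j$, we may discard all terms with $r+j$ odd. What remains of $F$ lies in $A_n$.
\end{proof}

\begin{proposition}[Spanning sets]\label{prop:span}
Let $n>2a$ and $d=\lceil n/2\rceil$. Then $\mathcal I_a(A_n)=\B_{a,n}$, and any $d$ of the moments $\IKM(a,n-a;2j+\sigma-1)$ span this space.
\end{proposition}

\begin{proof}
Put $H=A_n/(\theta+\sigma)A_n$, and let $A^{\leq r}$ be the span of the monomials of weight at most $r$. By Lemma \ref{lm:red}, $A^{\leq n}$ maps onto $H$. The injective operator $\theta+\sigma$ maps $A^{\leq n-1}$ into $A^{\leq n}$, and $\dim A^{\leq n}/A^{\leq n-1}=\lfloor n/2\rfloor+1$. For even $n$, it also maps $(zX^2-Y^2)^{n/2}$ into $A^{\leq n}$, because $\theta(zX^2-Y^2)=2zX^2$. Hence $\dim H\leq d$.

Let $j_1<\dots<j_d$ and $\varrho=I_0/K_0$. By Andr\'eief's identity, the determinant of the numbers $\IKM(b,n-b;2j_l+\sigma-1)$, with $0\leq b<d$ and $1\leq l\leq d$, equals
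\[
\int_{0<t_1<\dots<t_d}\det\big(\varrho(t_i)^b\big)\det\big(t_i^{2j_l}\big)\prod_{i=1}^dK_0(t_i)^nt_i^{\sigma-1}\D t_i .
\]
This is positive, since $\varrho$ is increasing. By \eqref{eq:IaX}, the classes of $z^{j_l}X^n$ are independent in $H$, so they form a basis. Now apply $\mathcal I_a$.
\end{proof}

\subsection{A matrix of moments}\label{ssec:matrix}

Fix integers $m\geq8$ and $\mu\geq1$, and a non-empty set $\mathcal S\subset\Z\cap[\mu,2\mu]$ whose elements are all less than $m$. For each $\beta\in\mathcal S$, fix finitely many rational closed functionals on $A_{m+\beta}$, including $\gamma^\infty$.

The integer $N$ is always taken large in terms of all the fixed data. With this understanding, the constants implied by $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $N\to\infty$. Put
\begin{align*}
\mathcal F&:=\Big\{\frac{z^\ell X^{m-j}Y^j}{(2\ell)!}\ \Big|\ 0\leq\ell\leq N,\ 0\leq j\leq m\Big\},\\
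\mathcal G_\beta&:=\Big\{\frac{z^{\ell'}X^{\beta-j}Y^j}{(2\ell')!}\ \Big|\ N\leq\ell'\leq2N,\ 0\leq j\leq\beta\Big\}.
\end{align*}
Let $\mathbf G$ be the matrix with rows $(\gamma(fg))_{f\in\mathcal F}$, where $\beta\in\mathcal S$, $g\in\mathcal G_\beta$, and $\gamma$ is one of the fixed functionals on $A_{m+\beta}$.

\begin{proposition}[Arithmetic of $\mathbf G$]\label{prop:arith}\leavevmode
\begin{enumerate}
\item[(a)] Every entry of $\mathbf G$ has absolute value at most $e^{O(N)}$.
\item[(b)] Every non-zero minor $\mathfrak D$ of $\mathbf G$ satisfies $\log|\mathfrak D|\geq-O(N^2m\mu\log m)$.
\item[(c)] The rows with $\gamma=\gamma^\infty$ span a space of dimension at most $21\mu N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R=7N$ and $n=m+\beta<2m$. The weight $w$ of a product $fg$ satisfies $n<w\leq R$. Write $f=\sum_{i=0}^mf_i(t)U^{m-i}V^i$. Lemma \ref{lm:red} gives
\[
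\mathbf G=\sum_{i=0}^m\mathbf G^{(i)},\qquad\text{where }\mathbf G^{(i)}\text{ has entries }\gamma\big(\red(f_iU^{m-i}V^ig)\big).
\]
The map $\red$ ignores exponents below $n$, and $g$ has weight at most $4N+\beta$. So the column of $\mathbf G^{(i)}$ indexed by $f$ is a linear function of the coefficients of $t^r$ in $f_i$ with $m-4N\leq r\leq m+2N$. Consequently
\begin{equation}\label{eq:rank}
\operatorname{rank}\mathbf G^{(i)}\leq R.
\end{equation}
In the same way, $\gamma^\infty(fg)$ depends on $f$ only through the coefficients of $t^r$ in $f_i$ with $|m-2i|\leq2\mu$ and $-4N-2\leq r\leq m+2N$. There are at most $(2\mu+1)R\leq21\mu N$ of these, which proves (c).

Let $q$ be a common denominator for the values of the fixed functionals on the monomials of weight $n$, for all $\beta\in\mathcal S$. Expand an entry of $\mathbf G^{(i)}$ using \eqref{eq:UV} and Definition \ref{def:red}. We obtain $e^{o(N)}$ terms, and each is the product of
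\begin{itemize}
\item an integer bounded independently of $N$, divided by $2^nq\,(2\ell)!\,(2\ell')!$;
\item $2n$ coefficients $\omega_{\nu,k}$, with indices $k=k_1,\dots,k_{2n}$;
\item one coefficient of a series $\psi_{r,\epsilon}$, with index $k=k_{2n+1}$, where $n\leq r\leq w$ and $|\epsilon-(m-2i)|\leq2\mu$. We put $k_{2n+1}=0$ when $\epsilon=0$.
\end{itemize}
The exponent of $t$ drops from $w$ to $n$, so $\kappa:=\sum_lk_l$ equals $w-n-1$ or $w-n$. We shall use the factorization
\begin{equation}\label{eq:three}
\frac{\prod_lk_l!}{(2\ell)!\,(2\ell')!}=\frac{\prod_lk_l!}{\kappa!}\cdot\frac{\kappa!}{w!}\cdot\frac w{1}\frac{(w-1)!}{(2\ell)!\,(2\ell')!}.
\end{equation}
Its last factor $w!/((2\ell)!(2\ell')!)$ is an integer not exceeding $2^RR^n$, and the first two factors are at most $1$. When $\epsilon\neq0$ we have $k_{2n+1}\leq r-1-n$, so the binomial coefficient in \eqref{eq:psi} is at most $2^R$. Together with \eqref{eq:omega}, this proves (a).

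For (b), write $D_k=\operatorname{lcm}(1,\dots,k)=e^{O(k)}$, with $D_0=1$. For every prime power $p^e$,
\[
\lfloor\kappa/p^e\rfloor-\sum_l\lfloor k_l/p^e\rfloor\leq\min\{4m,\lfloor R/p^e\rfloor\}.
\]
By Legendre's formula, $\kappa!/\prod_lk_l!$ therefore divides $\prod_{l=1}^{4m}D_{\lfloor R/l\rfloor}$. Similarly $\binom w\kappa$ divides $D_R$, so $w!/\kappa!$ divides $(2m)!\,D_R$.

Next, $4^k\binom xk\in\Z$ for $x\in\frac12\Z$. When $\epsilon=0$, the denominator in \eqref{eq:psi} is an integer between $1$ and $R$. Put
\[
\Delta:=4^mq\,(2m)!\,32^RD_R^2\prod_{l=1}^{4m}D_{\lfloor R/l\rfloor}=e^{O(N\log m)},
\]
and let $\Lambda_i\leq(3m)^{4\mu+1}$ be the product of $|\epsilon|$ over the non-zero integers $\epsilon$ with $|\epsilon-(m-2i)|\leq2\mu$. By \eqref{eq:omega}, \eqref{eq:psi} and \eqref{eq:three}, the matrix $\Delta\Lambda_i^R\mathbf G^{(i)}$ has integer entries.

Now take a minor $\mathfrak D$ of size $\rho\leq(m+1)(N+1)$, and expand it by multilinearity, writing each column as the sum of the corresponding columns of the $\mathbf G^{(i)}$. By \eqref{eq:rank}, a term vanishes if it uses more than $R$ columns of any one $\mathbf G^{(i)}$. Hence
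\[
\Delta^\rho\prod_{i=0}^m\Lambda_i^{R^2}\cdot\mathfrak D\in\Z .
\]
The logarithm of this multiplier is $O(N^2m\mu\log m)$.
\end{proof}

\begin{remark}
The cancellation of factorials above is an explicit instance of Andr\'e's theory of arithmetic Gevrey series \cite{Andre}, and the bound for multinomial coefficients is akin to a lemma in \cite[\S3]{Fischler}. The splitting by frequency is what produces the factor $m\mu$ in (b). Clearing denominators entry by entry would give $m^2$, which is too large for our purpose.
\end{remark}

\section{Wro\'nskians and non-vanishing}\label{sec:W}

In this section we show that the rows of $\mathbf G$ are independent, apart from those involving $\gamma^\infty$. The argument is of Shidlovskii's type \cite{Shidlovskii,BB}: a linear relation would produce a non-zero Wro\'nskian whose degree is smaller than its order of vanishing at the origin.

\subsection{Generating series}

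Put $\K=\Q(z)\subset\mathbb L=\Q((1/z))$ and $E_n=\K[X,Y]_n$, the forms of degree $n$ over $\K$. With the operator $\theta$, this is a differential module. The differential Galois group of the Bessel equation of order zero over $\mathbb C(t)$ is $\mathrm{SL}_2$ \cite{Kolchin}. Since $E_n$ is an $n$-th symmetric power, it follows that
\begin{equation}\label{eq:simple}
E_n\text{ is simple, and its endomorphisms are the rational scalars.}
\end{equation}

We equip $\K$ and $\mathbb L$ with the connection $\vartheta:=\theta+2-\sigma$. To a rational closed functional $\gamma$ on $A_n$ we attach the $\K$-linear map $\Gamma\colon E_n\to\mathbb L$ defined by
\begin{equation}\label{eq:Gamma}
\Gamma(h)=\sum_{k\geq0}\gamma(z^kh)\,z^{-k-1},\qquad h\in\Q[X,Y]_n.
\end{equation}
For every $h\in A_n$, equation \eqref{eq:Gamma} then holds modulo $\Q[z]$. Closedness gives $\gamma(z^k\theta h)=-(2k+\sigma)\gamma(z^kh)$, while $\vartheta z^{-k-1}=-(2k+\sigma)z^{-k-1}$. Hence
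\begin{equation}\label{eq:inhom}
\vartheta\Gamma(h)-\Gamma(\theta h)\in\Q[z]\qquad(h\in A_n).
\end{equation}

\begin{lemma}[The exceptional functional]\label{lm:split}
Let $n=m+\beta$. Suppose that there is a $\K$-bilinear map $\Psi\colon E_\beta\times E_m\to\K$ for which $B(g,f):=\Gamma(gf)-\Psi(g,f)$ satisfies
\[
\vartheta B(g,f)=B(\theta g,f)+B(g,\theta f).
\]
Then $\gamma\in\Q\gamma^\infty$.
\end{lemma}

\begin{proof}
Polarization gives a section of the multiplication map $E_\beta\otimes E_m\to E_n$ that commutes with $\theta$. Composing with it, we get a linear map $\Psi'\colon E_n\to\K$ such that $B':=\Gamma-\Psi'$ satisfies $\vartheta B'(h)=B'(\theta h)$.

By \eqref{eq:inhom}, the rational functions $\Psi'(X^{n-j}Y^j)$ solve a linear differential system whose only finite singularity is $z=0$. So they are Laurent polynomials. Hence there is a $k$ such that, for all $h\in z^kA_n$, the number $\gamma(h)$ is the coefficient of $z^{-1}$ in $B'(h)$.

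Extend $B'$ to $\widehat A_n$ by $\Q((1/t))$-linearity. The series $y=B'(U^{n-i}V^i)$ satisfies $\vartheta y=-(\epsilon t+\frac n2)y$, where $\epsilon=n-2i$. If $\epsilon\neq0$, comparing leading terms gives $y=0$. If $\epsilon=0$, then $y=ct^{\sigma-2-n/2}$ with $c\in\Q$. Thus $\gamma=c\gamma^\infty$ on $z^kA_n$, and Lemma \ref{lm:origin} finishes the proof.
\end{proof}

\subsection{Independence of the rows}

We keep the notation of \S\ref{ssec:matrix}.

\begin{proposition}[Non-vanishing]\label{prop:zero}
For each $\beta\in\mathcal S$, let $\gamma_{\beta,1},\dots,\gamma_{\beta,\delta_\beta}$ be rational closed functionals on $A_{m+\beta}$ that are linearly independent modulo $\Q\gamma^\infty$. Suppose that
\[
\sum_{\beta\in\mathcal S}(\beta+1)\delta_\beta\leq m\qquad\text{and}\qquad N>(2m+1)^2.
\]
Then the rows $(\gamma_{\beta,l}(fg))_{f\in\mathcal F}$, for $\beta\in\mathcal S$, $1\leq l\leq\delta_\beta$ and $g\in\mathcal G_\beta$, are linearly independent.
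\end{proposition}

\begin{proof}
Put $\mathcal P=\bigoplus_\beta E_\beta^{\delta_\beta}$, a differential module of dimension at most $m$. For $\mathbf p\in\mathcal P$ and $f\in E_m$, set
\[
\Phi(\mathbf p,f)=\sum_{\beta,l}\Gamma_{\beta,l}(p_{\beta,l}f),\qquad
\Pi(\mathbf p,f)=\vartheta\Phi(\mathbf p,f)-\Phi(\theta\mathbf p,f)-\Phi(\mathbf p,\theta f).
\]
The form $\Pi$ is $\K$-bilinear. By \eqref{eq:inhom}, it takes polynomial values on polynomial arguments.

Give $\Hom_\K(E_m,\mathbb L)$ the connection $(\nabla Q)(f)=\vartheta(Q(f))-Q(\theta f)$. Its submodule $E^*=\Hom_\K(E_m,\K)$ is simple by \eqref{eq:simple}. On $\mathcal P\oplus E^*$, define
\[
\nabla(\mathbf p,Q)=\big(\theta\mathbf p,\ \nabla Q-\Pi(\mathbf p,\cdot)\big),\qquad\Rem(\mathbf p,Q)=\Phi(\mathbf p,\cdot)-Q.
\]
Then $\Rem$ commutes with $\nabla$. As coordinates on $\mathcal P\oplus E^*$ we use the coefficients of the monomials in $X,Y$ in the entries of $\mathbf p$, together with the values $Q(h_j)$, where $h_j=X^{m-j}Y^j$.

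Suppose that the rows are dependent. Then there is a non-zero $\mathbf g\in\mathcal P$, whose coordinates are polynomials divisible by $z^N$ and of degree at most $2N$, such that
\[
\sum_{\beta,l}\gamma_{\beta,l}(z^kg_{\beta,l}h_j)=0\qquad(0\leq k\leq N,\ 0\leq j\leq m).
\]
Let $Q_0(h_j)$ be the polynomial part of $\Phi(\mathbf g,h_j)$, and put $v=(\mathbf g,Q_0)$. Then $\Rem(v)(h_j)$ has degree at most $-N-2$ in $z$. By induction on $k$:
\begin{itemize}
\item all coordinates of $\nabla^kv$ are polynomials;
\item its $\mathcal P$-coordinates are divisible by $z^N$ and have degree at most $2N+k$;
\item $\Rem(\nabla^kv)(h_j)$ has degree at most $-N-2+k$.
\end{itemize}
Let $M$ be the differential submodule generated by $v$. Let $M'\neq0$ be its projection to $\mathcal P$, of dimension $r\leq m$. The intersection $M\cap E^*$ is either $0$ or $E^*$.

Suppose first that $M\cap E^*=0$. Then $M$ is the graph of a linear map $\Psi\colon M'\to E^*$, and $\mathbf p\mapsto\Rem(\mathbf p,\Psi\mathbf p)$ intertwines $\theta$ with $\nabla$. By \eqref{eq:simple}, a simple submodule of $M'$ has the form $\{(c_1g,\dots,c_{\delta_\beta}g)\mid g\in E_\beta\}$ for some $\beta$ and some non-zero rational vector $(c_l)$. Restricting to it, Lemma \ref{lm:split} gives $\sum_lc_l\gamma_{\beta,l}\in\Q\gamma^\infty$. This contradicts the hypothesis.

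So $M\supset E^*$. Then $\rho:=\dim M=r+m+1$, and $v,\nabla v,\dots,\nabla^{\rho-1}v$ is a basis of $M$. Choose $r$ of the $\mathcal P$-coordinates that are independent on $M'$. Together with the $Q(h_j)$, they form a coordinate system on $M$. The determinant $W$ of our basis in this system is a non-zero polynomial divisible by $z^{rN}$.

On $M'$, each $\Phi(\cdot,h_j)$ is an $\mathbb L$-linear combination of the $r$ chosen coordinates. So column operations replace each column $Q(h_j)$ by $-\Rem(\cdot)(h_j)$ without changing $W$. Therefore
\[
rN\leq\deg W\leq2rN-(m+1)(N+2)+\tfrac12\rho(\rho-1).
\]
This gives $N\leq(m+1-r)N\leq\rho^2\leq(2m+1)^2$, a contradiction.
\end{proof}

\section{The approximate rank of the Bessel integrals}\label{sec:rank}

The functions attached to $\mathcal F$ are entire in $\log t$. This allows us to make them very small with few linear conditions, however many rows there are. For $\mathbf c\in\mathbb R^{\mathcal F}$, write $\phi_{\mathbf c}=\sum_fc_ff$, and extend $\mathcal I_a$ by $\mathbb R$-linearity.

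\begin{proposition}[Smallness on a large subspace]\label{prop:small}
There is an absolute constant $C_0\geq1$ with the following property. Let $m\geq8(a+1)$ and $1\leq\tau\leq m$. For large $N$, there is a subspace $\mathcal W\subset\mathbb R^{\mathcal F}$ of codimension at most $C_0(a+1)\tau N\log m$ such that
\[
|\mathcal I_a(\phi_{\mathbf c}\,g)|\leq e^{-\tau N}\|\mathbf c\|\qquad(\mathbf c\in\mathcal W,\ \beta\in\mathcal S,\ g\in\mathcal G_\beta).
\]
\end{proposition}

\begin{proof}
Put $P=\tau N$, $T=8P/m\leq8N$ and $t_0=Te^{-80\tau}$. Assume that $\|\mathbf c\|=1$, and write $\phi=\phi_{\mathbf c}$. We bound the integral of $(\phi g)^{[a]}=\sum_{i\leq a}\phi^{[i]}g^{[a-i]}$ on three ranges, using $|t|^{2\ell}/(2\ell)!\leq e^{|t|}$ throughout.

\emph{The range $t\geq T$.} For $t\geq3$ we have $K_0\leq K_1\leq e^{-t}$ and $I_1\leq I_0\leq e^t$. Since $m-2a-2\geq3m/4$, each $f\in\mathcal F$ satisfies
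\[
|(fg)^{[a]}(t)|\leq e^{2t}(2t)^{2m}e^{-(m-2a)t}\leq e^{-mt/2}
\]
for large $t$. So this range contributes at most $e^{-4P+o(N)}$.

\emph{A bound in the complex domain.} Put $t=e^u$. The series at the origin show that $I_0$, $tI_1$, $K_0$ and $tK_1$ are entire functions of $u$ and are $O((1+|u|)e^{2|t|})$. Let $h\in\mathcal F\cup\mathcal G_\beta$ have degree $\ell$ in $z$, and let $|t|\leq eT$. Since $(2m+1)eT\leq66P$, there is an absolute constant $c$ such that
\begin{equation}\label{eq:complex}
|h^{[i]}|\leq\frac{|t|^{2\ell}}{(2\ell)!}\,\big(c(1+|u|)\big)^me^{2m|t|}\leq\big(c(1+|u|)\big)^me^{66P}.
\end{equation}

\emph{The range $0<t\leq t_0$.} The element $g$ has degree $\ell'\geq N$ in $z$, so
\[
\frac{t^{2\ell'}}{(2\ell')!}\leq\Big(\frac{et_0}{2N}\Big)^{2N}\leq(4e)^{2N}e^{-160P}\leq e^{-155P}.
\]
By \eqref{eq:complex}, this range contributes at most $e^{(132-155)P+o(N)}$.

\emph{The range $t_0\leq t\leq T$.} Here $y=1+\log(T/t)$ runs over $[1,1+80\tau]$. Cover this interval by $O(\log m)$ intervals $[2^q,2^{q+1}]$ with $q\geq0$. Let $\mathcal W$ be the subspace on which each of $\phi^{[0]},\dots,\phi^{[a]}$ vanishes to order $\lceil200P\rceil$ at each midpoint $y_q=3\cdot2^{q-1}$. Its codimension is $O((a+1)P\log m)$.

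On the disc $|y-y_q|\leq2^q$ we have $\operatorname{Re}y>0$, so $|t|\leq eT$ there. By \eqref{eq:complex}, both $\phi^{[i]}$ and $g^{[i]}$ are at most $e^{66P+o(N)}$ on this disc. The interval $[2^q,2^{q+1}]$ lies in the concentric disc of half the radius. For $\mathbf c\in\mathcal W$, the Schwarz lemma therefore gives
\[
|(\phi g)^{[a]}|\leq2^{-200P}e^{132P+o(N)}\leq e^{-6P+o(N)}
\]
on that interval.

The three contributions add up to less than $e^{-P}$ when $N$ is large.
\end{proof}

\section{Lower bounds for the dimensions}\label{sec:proof}

\subsection{A constraint on nearby loop orders}

We now compare the two estimates for a suitable minor of $\mathbf G$.

\begin{proposition}[Few small dimensions in a short interval]\label{prop:key}
There is an absolute constant $C_1\geq1$ with the following property. Let $m\geq8(a+1)$ and $\mu\geq1$ be integers, and let $\mathcal S\subset\Z\cap[\mu,2\mu]$ have $s\geq1$ elements. If
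\begin{equation}\label{eq:hyp}
\sum_{\beta\in\mathcal S}(\beta+1)\dim_\Q\B_{a,m+\beta}\leq m,
\end{equation}
then $s^2\mu\leq C_1(a+1)\,m\log^2m$.
\end{proposition}

\begin{proof}
The hypothesis implies that $s\mu\leq m$ and that $\beta<m$ for all $\beta\in\mathcal S$. Put
\[
\tau=\frac{s\mu}{4C_0(a+1)\log m}\leq m.
\]
If $s<42$ or $\tau<1$, the conclusion follows at once from $s\mu\leq m$. So we assume that $s\geq42$ and $\tau\geq1$.

By Proposition \ref{prop:span}, we can expand the values of $\mathcal I_a$ on $A_{m+\beta}$ in a $\Q$-basis of $\B_{a,m+\beta}$. The coordinates are rational closed functionals. Keeping a maximal subfamily that is independent modulo $\Q\gamma^\infty$, we obtain
\begin{equation}\label{eq:expand}
\mathcal I_a=\xi_{\beta,0}\gamma^\infty+\sum_{l=1}^{\delta_\beta}\xi_{\beta,l}\gamma_{\beta,l}\quad\text{on }A_{m+\beta},
\end{equation}
with real $\xi_{\beta,l}$ and $\delta_\beta\leq\dim\B_{a,m+\beta}$. Since $\gamma^\infty(X^{m+\beta})=0<\mathcal I_a(X^{m+\beta})$, we may number the functionals so that $\xi_{\beta,1}\neq0$. Form $\mathbf G$ with these functionals and $\gamma^\infty$, and let $N$ be large.

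Call the rows that come from the $\gamma_{\beta,l}$ the main rows. They are independent, by \eqref{eq:hyp} and Proposition \ref{prop:zero}. Choose a maximal independent set among the $\gamma^\infty$-rows. By Proposition \ref{prop:arith}(c), it has at most $21\mu N\leq s\mu N/2$ elements. After deleting at most that many main rows, the remaining main rows and the chosen $\gamma^\infty$-rows are independent. So they contain a non-zero maximal minor $\mathfrak D$, of size at most $(m+1)(N+1)$. Proposition \ref{prop:arith}(b) gives
\begin{equation}\label{eq:lower}
\log|\mathfrak D|\geq-O(N^2m\mu\log m).
\end{equation}

The sets $\mathcal G_\beta$ have at least $s\mu N$ elements in total. So there are $k\geq s\mu N/2$ elements $g$ none of whose main rows was deleted. For each of them, replace the row $(\gamma_{\beta,1}(fg))_f$ by $\xi_{\beta,1}^{-1}(\mathcal I_a(fg))_f$. By \eqref{eq:expand}, this adds a combination of the other rows, so $\mathfrak D$ does not change. By Proposition \ref{prop:arith}(a), all rows still have Euclidean norm at most $e^{O(N)}$.

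Consider the submatrix formed by the $k$ new rows. By Proposition \ref{prop:small} and our choice of $\tau$, its norm on a subspace of codimension at most $s\mu N/4$ is at most $e^{-\tau N+o(N)}$. By the min--max principle, at least $k-s\mu N/4\geq s\mu N/4$ of its $k$ singular values are at most $e^{-\tau N+o(N)}$. The others are at most $e^{O(N)}$. By Hadamard's inequality, $|\mathfrak D|$ is at most the product of these singular values and the norms of the remaining rows. Hence
\begin{equation}\label{eq:upper}
\log|\mathfrak D|\leq O(mN^2)-\tfrac14s\mu\tau N^2 .
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper}, we find $s\tau=O(m\log m)$. By the definition of $\tau$, this is the assertion.
\end{proof}

\subsection{Counting the exceptions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call $n\in(x,2x]$ exceptional if $n>2a$ and $\dim\B_{a,n}\leq\delta$. Put
\[
s=\big\lceil25C_1(a+1)\,\delta\log^2(2x)\big\rceil .
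\]
It suffices to show that there are at most $13\delta s^2$ exceptional integers. This is clear if $x<6\delta s$.

Otherwise, put $\mu=\lfloor x/(6\delta s)\rfloor\geq x/(12\delta s)$. Cover the integers in $(x,2x]$ by at most $x/\mu+1\leq13\delta s$ intervals $[m+\mu,m+2\mu]$, with $m$ an integer and $m+\mu\in(x,2x]$. Each such $m$ satisfies $8(a+1)\leq x/2\leq m\leq2x$.

Suppose that one of these intervals contains $s$ exceptional integers $m+\beta$. The sum in \eqref{eq:hyp} is then at most $3\mu s\delta\leq x/2\leq m$. So Proposition \ref{prop:key} gives
\[
\frac{sx}{12\delta}\leq s^2\mu\leq2C_1(a+1)\,x\log^2(2x),
\]
which contradicts the choice of $s$. Thus each interval contains fewer than $s$ exceptional integers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $\delta=\lfloor3x^{1/3}/\log^2x\rfloor$ with $x$ large. By Theorem \ref{thm:main}, all but $O(x/\log^2x)$ integers $n\in(x,2x]$ satisfy $\dim\B_{a,n}>\delta$. Here and below the implied constants depend on $a$. Summing over dyadic intervals and using Proposition \ref{prop:span}, we obtain (a).

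For $n=2k+1$ or $n=2k+2$, we have $\lceil n/2\rceil=k+1$. By Proposition \ref{prop:span}, the $a$-th row of $\mathbf M_k$ or $\mathbf N_k$ then spans a subspace of codimension at most one in $\B_{a,n}$. The same choice of $\delta$ gives (b).

For (c), take $\delta=1$ and sum over dyadic intervals. We find that $\dim\B_{a,n}\geq2$ for all but $O(\log^5x)$ integers $n\leq x$. If $\lceil n/2\rceil$ of the moments were rational, Proposition \ref{prop:span} would give $\B_{a,n}=\Q$.
\end{proof}

\begin{remark}
Proposition \ref{prop:key} says nothing when $s=1$. The analytic gain in \eqref{eq:upper} overtakes the arithmetic loss in \eqref{eq:lower} only when at least a constant multiple of $\log^2m$ loop orders are used together. Removing the exceptional set, and in particular deciding the case of $\B_{0,5}$, would need a further idea.
\end{remark}

\end{document}
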